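\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,typearea,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Relative Bogomolov for curves that become vertical]{The Relative Bogomolov Conjecture for curves that become vertical modulo a prime}
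\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11G50, 14G40, 14K15}

\begin{abstract}
We prove the Relative Bogomolov Conjecture for a curve in an arbitrary abelian scheme, provided that one component of its reduction modulo one prime lies in a single abelian variety. Under this hypothesis we obtain S.~Zhang's conjecture on small specializations in simple abelian schemes, in every relative dimension. The proof compares the inseparability of multiplication by $p$ with a multiplicity estimate that comes from the spectral gap of the monodromy action. The conjecture without the hypothesis is not settled here.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth irreducible curve over $\Qbar$ and let $A\to S$ be an abelian scheme of relative dimension $g$. A symmetric, relatively ample line bundle $L$ on $A$ defines a fiberwise N\'eron--Tate height $\hat h\colon A(\Qbar)\to[0,\infty)$. We call a section of $A\to S$ \emph{generating} if it lies in no proper algebraic subgroup of the geometric generic fiber.

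\begin{conjecture}\label{ConjCurve}
Suppose $g\ge2$ and let $P$ be a generating section. Then there is $\epsilon>0$ such that $\{s\in S(\Qbar):\hat h(P(s))\le\epsilon\}$ is finite.
\end{conjecture}

If the geometric generic fiber is simple, then ``generating'' means ``not torsion''. In this case the conjecture goes back to S.~Zhang's ICM address \cite[\S4]{ZhangICM}.

\subsection{The Relative Bogomolov Conjecture}
Conjecture~\ref{ConjCurve} is the case of curves of the Relative Bogomolov Conjecture of Dimitrov, Gao, and Habegger \cite[Conjecture~1.2]{DGHRBC}. They showed that this conjecture, together with \cite{DGH}, yields the uniform Mordell--Lang bound asked for by Mazur. K\"uhne \cite{KuehneEqui} then obtained that bound unconditionally.

Most neighboring statements are now theorems. The isotrivial case is due to Ullmo \cite{Ullmo} and Zhang \cite{ZhangEqui}. The statement for torsion points, that is, for $\epsilon=0$, was proved by Masser and Zannier \cite{MZ} for curves and by Gao and Habegger \cite{GH} in general. Proofs of the full Zilber--Pink conjecture have been announced; see the account in \cite{DO}.

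For points of small positive height on a section much less is known. DeMarco and Mavraki \cite[Theorem~1.4]{DM} proved Conjecture~\ref{ConjCurve} when $A$ is isogenous to a fibered product of elliptic surfaces, and K\"uhne \cite{KuehneRBC} treated all subvarieties of such products. These proofs compare the limit measures attached to different factors. If the generic fiber has Picard number one, then there is only one such measure and nothing to compare it with.

\subsection{Main result}
Let $p$ be a prime. We say that $P$ \emph{becomes vertical modulo $p$} if there are a place of $\Qbar$ above $p$, an abelian variety $A_0$ over $\overline{\FF}_p$, and a sequence of points $s\in S(\Qbar)$ such that
\begin{enumerate}
\item[(i)] each $A_s$ has good reduction isomorphic to $A_0$, and
\item[(ii)] the reductions of the points $P(s)$ have unbounded order.
\end{enumerate}
Geometrically, the closure of $P(S)$ in a suitable integral model of $A$ contains a curve that lies in one closed fiber. This is a condition on one component of the reduction at one prime. Nothing is assumed about the other components, the Newton polygon of $A_0$, or the endomorphisms of $A$. The family need not degenerate anywhere.

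\begin{theorem}\label{MainThm}
Conjecture~\ref{ConjCurve} holds for every generating section that becomes vertical modulo some prime.
\end{theorem}

So on a counterexample, at every finite place, the order of the reduction of $P(s)$ would be bounded in terms of the isomorphism class of the good reduction of $A_s$ alone.

For hyperelliptic Jacobians, wild ramification at $2$ produces vertical components, and they can be read off from the equation. We write $f_x=\partial f/\partial x$.

\begin{corollary}\label{CorHyp}
Let $g\ge2$, let $f\in\ZZ[t,x]$ be monic of degree $2g+1$ in $x$, and let $a\in\ZZ[t]$. Suppose that $f_x(t,a(t))\not\equiv0\pmod 2$, and that there is $t_0\in\overline{\FF}_2$ for which $f(t_0,x)$ is separable and $f_x(t_0,x)$ has $g$ distinct roots, one of which is $a(t_0)$. Suppose that the Jacobian of $y^2=f(t,x)$ over $\QQ(t)$ is geometrically simple. Then there is $\epsilon>0$ such that
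\[
\hat h\Bigl(\bigl[(a(t),\sqrt{f(t,a(t))})-\infty\bigr]\Bigr)>\epsilon
\]
for all but finitely many $t\in\Qbar$.
\end{corollary}

For example, this applies to the point with $x=t$ on $y^2=x^{2g+1}+x+t$ for every odd $g\ge3$.

Here is the idea of the proof of Theorem~\ref{MainThm}, say for a simple non-isotrivial family. Let $k$ be a large power of $p$ and let $\tau>0$ be small. The curve $kP(S)$ has degree about $k^2$. But $[k]$ is inseparable on the vertical component, so the reduced image of this component has degree only $O(k)$. Hence we can find a small section $F$ of $L^n$ that vanishes to order about $\tau n$ along this image and has degree only $O(k\tau^gn)$ in the direction of $S$. If $P$ has infinitely many small values, the product formula forces $F$ to vanish along $kP(S)$ to order about $\tau n$, up to a logarithm. In \S\ref{SecMult} we show that such vanishing requires degree about $k^2\tau^gn$ in the direction of $S$, again up to logarithms. The spare factor $k$ gives a contradiction. This argument is carried out in \S\ref{SecProof}, and Corollary~\ref{CorHyp} is proved in \S\ref{SecHyp}.

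Extrapolation by congruences modulo $p$ goes back to Dobrowolski. It was applied to the Bogomolov problem by Amoroso and David \cite{AD} for tori and by Galateau \cite{Galateau} for constant abelian varieties, using translates by $p$-torsion points. We use no such translates. Our estimates for derivatives are those of Bost's slope method \cite{Bost}. The use of monodromy on the Betti foliation in height problems is familiar from \cite{CGHX}.

We stress that Theorem~\ref{MainThm} falls short of the full conjecture. It says nothing about subvarieties of dimension at least two. It also leaves open the sections that become vertical modulo no prime, since for them the factor $k$ is not gained.

\section{A multiplicity estimate along multiples of a section}\label{SecMult}

In this section we work over $\CC$.

\subsection{Basic setup}
Let $S$ be a smooth irreducible curve with smooth compactification $\overline S$. Let $B\to S$ be a non-isotrivial abelian scheme of relative dimension $b\ge2$ whose geometric generic fiber is simple, and let $Q$ be a non-torsion section. Let $L$ be a symmetric, rigidified, relatively ample line bundle on $B$ with its canonical metric. Let $M$ be a line bundle on $\overline S$ with a smooth metric whose curvature form $c_1(M)$ is semipositive. We also write $M$ for its pull-back to $B$. Implied constants in this section depend only on these data.

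\begin{proposition}\label{PropMult}
There are $c>0$ and integers $k_0,N\ge2$ with the following property. Let $k\ge k_0$ and $n\ge1$ be integers, let $0<t\le k^{-N}$, and let $\varepsilon>0$ satisfy $\varepsilon n\in\ZZ$. Let $F$ be a non-zero section of $L^{n}\otimes M^{\varepsilon n}$ with bounded norm on $B(\CC)$. If $F|_{B_s}$ vanishes at $kQ(s)$ to order at least $tn$ for all $s$, then
\[
\varepsilon\ge c\,\frac{k^2t^b}{\log(1/t)}.
\]
\end{proposition}

We recall the Betti coordinates; see \cite[\S2]{CGHX} or \cite[\S2]{DGH}. The universal cover $\widetilde S$ of $S(\CC)$ is a disc. The pull-back of $B$ to it is real-analytically isomorphic to $\widetilde S\times\TT$, where $\TT=\RR^{2b}/\ZZ^{2b}$ carries its Haar probability measure. The group $\Gamma=\pi_1(S(\CC))$ acts diagonally, and by automorphisms on $\TT$. The \emph{leaves} $\widetilde S\times\{\xi\}$ are holomorphic. The curvature of $L$ vanishes on each leaf and is translation invariant on each fiber. The section $Q$ lifts to a real-analytic map $\beta\colon\widetilde S\to\RR^{2b}$ with
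\[
\beta(\gamma s)=\gamma\beta(s)+c_\gamma,\qquad c_\gamma\in\ZZ^{2b}.
\]
The differential $d\beta_s$ is $\CC$-linear for the complex structure of the fiber at $s$. So it has rank $0$ or $2$. We fix generators $\gamma_1,\dots,\gamma_l$ of $\Gamma$.

\begin{lemma}\label{LemMono}
\begin{enumerate}
\item[(i)] No line in $\RR^{2b}$ is stable under $\Gamma$.
\item[(ii)] If $u\in L^2(\TT)$ has mean zero, then $\|u\|_2\ll\max_i\|u-u\circ\gamma_i\|_2$.
\item[(iii)] The image of $\beta$ lies in no proper affine subspace.
\end{enumerate}
\end{lemma}

\begin{proof}
The connected algebraic monodromy group is semisimple \cite[4.2.9]{Deligne}. It fixes no non-zero vector, by the theorem of the fixed part. Hence $\Gamma$ acts through a virtually abelian group on no non-zero subquotient of $\RR^{2b}$. This gives (i). By a theorem of Bekka and Guivarc'h \cite[Theorem~5]{BG}, a group of automorphisms of a torus has a spectral gap unless it acts through a virtually abelian group on a non-trivial quotient torus. This gives (ii).

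Let $H$ be the Zariski closure of the group of affine maps $\xi\mapsto\gamma\xi+c_\gamma$. Its unipotent radical is the group of translations in $H$. By Andr\'e's theorem \cite[Theorem~1]{Andre}, $H^0$ is normal in the generic Mumford--Tate group of the $1$-motive $[\ZZ\to B]$ given by $Q$. So these translations form a rational Hodge substructure of $H_1(B_s)$ for very general $s$. As such a fiber is simple, $H$ contains all translations or none. In the second case $H$ is reductive and has a fixed point, so the cocycle $(c_\gamma)$ is rationally trivial. Then $Q$ is torsion by Manin's theorem of the kernel, which is excluded. The affine span of $\beta(\widetilde S)$ is stable under $H$, and (iii) follows.
\end{proof}

\subsection{The Betti image of a multiple}
We show that the surface $k\beta$ in $\TT$ hardly overlaps itself at scales that are polynomially small in $k$.

\begin{lemma}\label{LemSep}
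There are a closed disc $\Delta\subseteq\widetilde S$ and integers $k_0,N\ge2$ with the following property. For $k\ge k_0$ and $0<r\le k^{-N/2}$ there is a measurable set $\Delta'\subseteq\Delta$, of at least half the area of $\Delta$, such that for every $\xi\in\TT$ the set
\[
\{s\in\Delta':\dist(k\beta(s),\xi)\le r\}
\]
has area $\ll r^2/k^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{LemMono}(iii), $\beta$ is an immersion on a dense open set. Near a point of this set, and in suitable affine coordinates on $\RR^{2b}$, its image is the graph of an analytic map $h$ from a neighborhood of $0\in\RR^2$ to $\RR^{2b-2}$.

We claim that $\partial_wh$ is non-constant for every unit vector $w\in\RR^2$. Otherwise a fixed vector $v\ne0$ lies in the image of $d\beta_s$ for all $s$ in an open set. By analytic continuation and equivariance, the span $V$ of $\Gamma v$ then lies in the image of $d\beta_s$ wherever the rank is $2$. The case $\dim V=1$ contradicts Lemma~\ref{LemMono}(i). If $\dim V=2$, then $\beta$ takes values in a coset of $V$. This contradicts Lemma~\ref{LemMono}(iii), since $b\ge2$.

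Put $h_{w,\rho}(x)=(h(x+\rho w)-h(x))/\rho$. This is analytic in $(x,w,\rho)$ and equals $\partial_wh$ at $\rho=0$. By the claim and compactness of the circle, there are $\rho_0>0$ and $j_0\ge 1$ as follows. For every $w$ and every $\rho\in[0,\rho_0]$, some coordinate of $h_{w,\rho}$ has a directional derivative of order between $1$ and $j_0$ that is $\gg1$ in modulus throughout $|x|\le\rho_0$. The one-variable sublevel estimate, applied on the lines in that direction, gives
\begin{equation}\label{EqSublevel}
\operatorname{area}\{|x|\le\rho_0:|h_{w,\rho}(x)-y|\le\sigma\}\ll\sigma^{1/j_0}
\end{equation}
for all $y$ and all $\sigma>0$.

Choose $\Delta$ so small that $\beta$ is bi-Lipschitz on it and $\beta(\Delta)$ lies above $|x|\le\rho_0/4$. Call $s\in\Delta$ bad if there are $s'\in\Delta$ and $a\in\ZZ^{2b}\setminus\{0\}$ with
\[
|\beta(s')-\beta(s)-a/k|\le2r/k.
\]
Only $O(k^{2b})$ vectors $a$ can occur. Write $a/k=(\rho w,y)$ in our coordinates. As $h$ is Lipschitz and $r$ is small, we have $1/k\ll\rho\le\rho_0$. If $\beta(s)=(x,h(x))$, then $|h(x+\rho w)-h(x)-y|\ll r/k$, and so $|h_{w,\rho}(x)-y/\rho|\ll r$. By \eqref{EqSublevel} the bad points have area $\ll k^{2b}r^{1/j_0}$. Take $N=2(2b+1)j_0$, take $k_0$ large, and let $\Delta'$ be the set of points that are not bad. If $s,s'\in\Delta'$ and $k\beta(s)$, $k\beta(s')$ are within $2r$ of each other in $\TT$, then $|\beta(s)-\beta(s')|\le2r/k$. Hence $|s-s'|\ll r/k$.
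\end{proof}

\subsection{An energy bound along the leaves}
Let $F$ be as in Proposition~\ref{PropMult} and put $\varphi=\frac1n\log\|F\|^2$. This function is bounded above, and it is finite almost everywhere. Let $\mu\in\RR$ be a median of $\varphi$ on $\Delta\times\TT$. For $\lambda>0$ define the locally Lipschitz function
\[
\psi_\lambda=\max\{-\lambda,\min\{\lambda,\varphi-\mu\}\}.
\]
We write $H^1(\Delta)$ for the Sobolev space $W^{1,2}$ of the disc.

\begin{lemma}\label{LemEnergy}
We have $\int_{\TT}\|\psi_\lambda(\cdot,\xi)\|^2_{H^1(\Delta)}\,d\xi\ll\lambda\varepsilon$.
\end{lemma}

\begin{proof}
Choose a smooth convex function $\chi$ on $\RR$ that vanishes near $-\infty$ and satisfies $0\le\chi'\le4\lambda$, with $\chi''\ge1$ on $[\mu-\lambda,\mu+\lambda]$. Then $\chi(\varphi)$ is smooth and bounded on $B(\CC)$. So its fiber average $U$ is smooth and bounded on $S(\CC)$. On a leaf we have $dd^c\varphi=-\varepsilon c_1(M)$ away from the zeros of $F$. Therefore
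\[
dd^cU+4\lambda\varepsilon\,c_1(M)\ge\int_{\TT}\chi''(\varphi)\,d\varphi\wedge d^c\varphi\;d\xi\ge0,
\]
where the derivatives of $\varphi$ are taken along the leaves. As $U$ is bounded, it extends across the punctures as a $4\lambda\varepsilon c_1(M)$-subharmonic function on $\overline S$. So the left side has mass at most $4\lambda\varepsilon\deg M$. It follows that
\[
E:=\int_{S(\CC)}\int_{\TT}d\psi_\lambda\wedge d^c\psi_\lambda\;d\xi\ll\lambda\varepsilon .
\]

It remains to bound the $L^2$-norm. Fix a relatively compact disc $D\subseteq\widetilde S$ that contains $\Delta$ and all $\gamma_i\Delta$. Let $u(\xi)$ be the mean of $\psi_\lambda(\cdot,\xi)$ on $D$. The Poincar\'e inequality on $D$ gives $\|\psi_\lambda-u\|^2_{L^2(D\times\TT)}\ll E$. Since $\psi_\lambda(\gamma_is,\gamma_i\xi)=\psi_\lambda(s,\xi)$, we get $\|u-u\circ\gamma_i\|_2^2\ll E$. By Lemma~\ref{LemMono}(ii), the mean $u_0$ of $u$ satisfies $\|\psi_\lambda-u_0\|^2_{L^2(\Delta\times\TT)}\ll E$. Finally $0$ is a median of $\psi_\lambda$ on $\Delta\times\TT$, so $u_0^2\ll E$.
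\end{proof}

\subsection{Completion of the proof of Proposition~\ref{PropMult}}
Let $0<r\le k^{-N/2}$ and let $\Delta'$ be as in Lemma~\ref{LemSep}. The tube
\[
Z=\{(s,\xi)\in\Delta'\times\TT:\dist(k\beta(s),\xi)\le r\}
\]
has volume $\gg r^{2b}$.

In two real dimensions we have $\|u\|_{L^q(\Delta)}\ll\sqrt q\,\|u\|_{H^1(\Delta)}$ uniformly for $q\ge2$. Take $q=2+\log(1/\alpha)$ and apply H\"older's inequality. We find that the integral of $u^2$ over a set of area at most $\alpha\le1/2$ is $\ll\alpha\log(1/\alpha)\|u\|_{H^1(\Delta)}^2$. We apply this on each leaf. Lemmas~\ref{LemSep} and~\ref{LemEnergy} give
\[
\int_Z\psi_\lambda^2\ll\frac{r^2\log(1/r)}{k^2}\,\lambda\varepsilon.
\]
Set
\[
\sigma=\frac{\varepsilon\log(1/r)}{k^2r^{2b-2}}.
\]
Then for every $\lambda>0$, the proportion of $Z$ on which $|\varphi-\mu|\ge\lambda$ is $\ll\sigma/\lambda$. Hence the mean of $|\varphi-\mu|^{1/2}$ on $Z$ is $\ll\sigma^{1/2}$. The same bound then holds on the slice of $Z$ above some $s\in\Delta'$.

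Use exponential coordinates $z$ on $B_s$ centered at $kQ(s)$, with the norm given by $L$. The slice contains a ball $|z|\le R$ with $r\ll R\ll r$. For a fixed $c'>0$, the function $v=\varphi-\mu+c'|z|^2$ is plurisubharmonic. The mean of $|v|^{1/2}$ on the ball is $\ll(\sigma+r^2)^{1/2}$. The Hardy--Littlewood mean value inequality for the exponent $1/2$, which is valid for non-negative subharmonic functions (see the proof of \cite[\S9, Lemma~2]{FS}), applies to $\max\{v,0\}$. It gives the first of the two bounds
\[
\sup_{|z|\le R/2}v\le O(\sigma+r^2),\qquad
\sup_{|z|\le R/4}v\ge-O(\sigma+r^2).
\]
The second follows directly from the bound for the mean.

The vanishing hypothesis says that $v(z)\le2t\log|z|+O_F(1)$ near $0$. Moreover, $\sup_{|z|\le\rho}v$ is a convex function of $\log\rho$. So the two suprema differ by at least $2t\log2$. We conclude that $t\le c''(\sigma+r^2)$ for a fixed $c''\ge1$. Now take $r^2=t/(2c'')$, which is allowed since $t\le k^{-N}$. Then $\sigma\gg t$, and this is the assertion. \qed

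\section{Proof of the main result}\label{SecProof}

Let $P$ be as in Theorem~\ref{MainThm} and let $p$ be a prime modulo which it becomes vertical. We assume that there are pairwise distinct $s_1,s_2,\ldots\in S(\Qbar)$ with $\hat h(P(s_i))\to0$, and we derive a contradiction.

\subsection{Basic setup}\label{SubsecSetup}
We are free to change $L$, to add or remove finitely many points of $S$, and to make a finite base change. So we may assume that $A$ is isogenous to a product of abelian schemes with simple geometric generic fibers. The projection of $P$ to each factor is not torsion, and it has small values at the $s_i$.

If all factors are elliptic, we contradict \cite[Theorem~1.4]{DM}. If a factor of dimension at least $2$ is isotrivial, we may assume that it is constant. The image of $P$ in it is then a non-torsion point or a curve in a simple abelian variety, and we contradict \cite{ZhangEqui}. Thus we may assume that $A$ has an endomorphism $e$ whose image $B$ is non-isotrivial, of relative dimension $b\ge2$, and has simple geometric generic fiber. Put $Q=eP$. If $A$ itself is simple, then we take $e=1$.

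\medskip
\noindent\emph{The integral model.}
We may assume that $A$ has a level-$\ell$ structure, with $\ell\ge3$ prime to $p$, and that all data are defined over a number field $K$. Consider the fine moduli scheme over $\cO_K[1/\ell]$ of abelian varieties with this level and a polarization of the same degree as that of $A$ \cite[Chapter~7]{MFK}. The moduli map of $S$ is not constant. Let $\cS$ be the normalization, in $K(S)$, of the closure of its image. This is a normal quasi-projective arithmetic surface, and it is finite over the moduli scheme. We replace $S$ by $\cS_K$.

Let $\cA\to\cS$ be the pull-back of the universal abelian scheme. The polarization gives a symmetric, rigidified, relatively ample line bundle $\cL$ on $\cA$, and we take $L=\cL_K$. The endomorphism $e$ extends to $\cA$, as $\cS$ is normal \cite[Proposition~I.2.7]{FC}. Its image $\cB$, with the reduced structure, is integral and flat over $\ZZ$. It has dimension $b+2$ and generic fiber $B$. We do not need $\cB$ to be an abelian scheme.

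Let $\cX$ be a resolution of singularities of the closure of $P(S)$ in $\cA$. It is regular, and projective and birational over $\cS$. The section extends to a morphism $P\colon\cX\to\cA$.

Up to automorphisms, $A_0$ has only finitely many polarizations of given degree \cite[Theorem~18.1]{Milne}. So the points $s$ in conditions (i) and (ii) of the introduction reduce to finitely many closed points of $\cS$. By (ii), $P$ takes infinitely many values on the fiber of $\cX$ above one of them, say $s_0$. Hence \emph{there is an integral projective curve $C\subseteq\cX$ that maps to $s_0$ and on which $P$ is not constant.} All degrees on $C$ are taken over $\FF_p$. We have $\deg(P^*\cL|_C)>0$.

\medskip
\noindent\emph{Adelic line bundles.}
We use three results of Yuan and Zhang \cite{YZ}.
\begin{enumerate}
\item[(a)] The bundle $\cL$ extends to a nef adelic line bundle $\overline L$ on $\cA$. It induces the canonical metrics on every fiber, and its height is $\hat h$ \cite[\S6.1]{YZ}.
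\item[(b)] Let $\overline H$ be a nef adelic line bundle on a quasi-projective arithmetic variety of dimension $d$. The number of effective sections of $n\overline H$ is $\exp(\overline H^dn^d/d!+o(n^d))$ \cite[Theorems~5.2.1 and~5.2.2]{YZ}. These sections are regular and have norm at most $1$ at all places.
\item[(c)] For a nef adelic line bundle of positive geometric degree on a curve, the Galois orbits of pairwise distinct points with heights tending to $0$ equidistribute at every place towards the normalized curvature measure \cite[Theorems~5.3.3 and~5.4.3]{YZ}.
\end{enumerate}
Fix an ample hermitian line bundle $\overline M=(\cM,\|\cdot\|)$ on a normal projective compactification of $\cS$. Let $h_M\ge0$ be its height. In what follows $c_0,c_1,\ldots$ are positive constants that depend only on the data fixed in this subsection.

By the Lang--N\'eron theorem, $Q$ has positive N\'eron--Tate height over the function field. The same is then true of $P$, so $P^*\overline L$ has positive geometric degree. Silverman's limit formula \cite[Theorem~B]{Silverman} gives
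\begin{equation}\label{EqBounded}
h_M(s_i)\le c_1\quad\text{for all }i.
\end{equation}

Let $h_C\ge0$ be the height attached to the vertical divisor $C$. Its local term at a place $v$ is $-\log|\varpi(s)|_v$ if $s$ reduces at $v$ to a point of $C$ at which $\varpi$ is a local equation of $C$. Otherwise the local term is $0$. Thus $h_C$ is a positive multiple of the Galois average of a continuous, compactly supported function on the Berkovich analytification of $S$ at one place. The integral of this function against the curvature of $P^*\overline L$ is a positive multiple of $\deg(P^*\cL|_C)$. By (c),
\begin{equation}\label{EqKappa}
\kappa:=\lim_{i\to\infty}h_C(s_i)>0.
\end{equation}

\subsection{An auxiliary section}
Fix an embedding $K\to\CC$ and let $N$ be the integer that Proposition~\ref{PropMult} attaches to $B$ and $Q$. Put
\[
d_0=\deg(Q^*\cL|_C)\ge0,\qquad d_1=\bigl|\deg\cO_{\cX}(C)|_C\bigr|,\qquad c_0=4(d_0+d_1+1).
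\]
Let $k$ be a large power of $p$ and set
\begin{equation}\label{EqParam}
\tau=k^{-N},\qquad\eta=\frac{\kappa\tau}{16},\qquad\varepsilon=c_2k\tau^b,
\end{equation}
where the integer $c_2$ is fixed in the next lemma. By the Weil bound there is a regular closed point $y$ of $C$ with
\begin{equation}\label{EqDegy}
c_0k/\tau\le\deg y\le2c_0k/\tau.
\end{equation}
Let $z=kQ(y)$. It is a closed point of $\cB$, and we write $\fm_z$ for the maximal ideal of $\cO_{\cB,z}$. From now on $n$ is large in terms of $k$, and both $m=\tau n$ and $\varepsilon n$ are integers.

\begin{lemma}\label{LemAux}
For a suitable $c_2$, independent of $k$ and $n$, there is a non-zero section $F$ of $\cL^n\otimes\cM^{\varepsilon n}$ on $\cB$ that vanishes modulo $\fm_z^m$. Its norm is at most $1$ at the finite places and at most $2\exp(\eta n)$ at the infinite places.
\end{lemma}

\begin{proof}
Let $\overline\cO(\eta)$ be the trivial bundle with its archimedean norms multiplied by $\exp(-\eta)$. Consider $\overline H=\overline L+\varepsilon\overline M+\overline\cO(\eta)$ on $\cB$. All three summands are nef. Hence
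\[
\overline H^{b+2}\ge\varepsilon\,\overline L^b\cdot\overline M\cdot\overline\cO(\eta)\gg\varepsilon\eta\gg c_2k\tau^{b+1},
\]
with implied constants independent of $c_2$ and $k$. By (b), the logarithm of the number of effective sections of $n\overline H$ is $\gg c_2k\tau^{b+1}n^{b+2}$.

Over $\ZZ_{(p)}$, a flat projective closure of $\cB$ has a finite morphism to $\mathbb{P}^{b+1}$. So $\cO_{\cB,z}/\fm_z^m$ is generated by $O(1)$ elements over a regular local ring of dimension $b+2$, and it is killed by the $m$-th power of the maximal ideal of this ring. With \eqref{EqDegy} we obtain
\[
\log\#(\cO_{\cB,z}/\fm_z^m)\ll m^{b+2}\deg y\ll k\tau^{b+1}n^{b+2}.
\]
If $c_2$ is large, then two distinct effective sections agree modulo $\fm_z^m$. Let $F$ be their difference.
\end{proof}

Write $\cN=e^*\cL^n\otimes\cM^{\varepsilon n}$. We view $e^*F$ as a section of $\cN$ on the abelian scheme $\cA\times_{\cS}\cX\to\cX$. Let $\mathcal I$ be the ideal of the section $kP$, and let $\Omega$ be the bundle of invariant differentials on $\cX$. Let $T\ge0$ be maximal such that $e^*F$ is a section of $\mathcal I^T\cN$. Since $\mathcal I^T/\mathcal I^{T+1}=\Sym^T\Omega$, the leading jet of $e^*F$ is a non-zero section
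\[
G\in H^0\bigl(\cX,\Sym^T\Omega\otimes(kP)^*\cN\bigr).
\]
The map $e\colon A\to B$ is smooth. So $F|_{B_s}$ vanishes at $kQ(s)$ to order at least $T$ for all $s\in S$. We denote by $w\ge0$ the order of vanishing of $G$ along $C$.

\subsection{The gain from inseparability}
\begin{lemma}\label{LemInsep}
If $T\le m/4$, then $w>m/4$.
\end{lemma}

\begin{proof}
Choose regular parameters $\varpi,u$ of $R=\cO_{\cX,y}$ such that $\varpi$ is an equation of $C$. We claim that
\begin{equation}\label{EqIdeal}
(kQ)^*\fm_z\subseteq\mathfrak a:=(\varpi,u^k).
\end{equation}
Indeed, $Q$ maps $C$ into the abelian variety $\cA_{s_0}$, which is defined over a finite field. On this variety $[k]$ factors through the relative Frobenius morphism of exponent $k$. So every local function pulled back by $kQ$ restricts to a $k$-th power on $C$. If it vanishes at $y$, then it does so to order at least $k$. This proves \eqref{EqIdeal}.

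The completed local ring of $\cA\times_{\cS}\cX$ at $kP(y)$ is $\widehat R[[x_1,\dots,x_g]]$, with $\mathcal I=(x_1,\dots,x_g)$. By \eqref{EqIdeal}, the pull-back of $\fm_z$ under $e$ lies in $\mathfrak a+\mathcal I$. Hence $e^*F$ lies in $(\mathfrak a+\mathcal I)^m$, and the coordinates of $G$ lie in $\mathfrak a^{m-T}$.

Suppose $w\le m/4$. The section $G$ induces a non-zero section of
\[
\bigl(\Sym^T\Omega\otimes(kP)^*\cN\otimes\cO_{\cX}(-wC)\bigr)\big|_C,
\]
which vanishes at $y$ to order at least $k(m-T-w)\ge km/2$. Both $\Omega$ and $\cM$ are trivial on $C$, since $C$ maps to a point of $\cS$. So the displayed bundle is a direct sum of copies of one line bundle, of degree at most $nk^2d_0+wd_1$. By \eqref{EqDegy},
\[
2(d_0+d_1+1)nk^2\le\frac{km}{2}\deg y\le nk^2d_0+wd_1.
\]
This is impossible, as $w\le n$.
\end{proof}

\subsection{A height inequality for the leading jet}
We interpret $T\log(n/T)$ as $0$ if $T=0$.

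\begin{lemma}\label{LemHeight}
If $s\in S(\Qbar)$ and $G(s)\ne0$, then
\[
w\,h_C(s)\le n\bigl(k^2\hat h(Q(s))+\varepsilon h_M(s)+\eta\bigr)
+c_3(T+1)(1+h_M(s))+\frac T2\log\frac nT.
\]
\end{lemma}

\begin{proof}
We work over a number field over which $s$ is rational and $A_s$ is semistable. Sums over places, heights, and slopes have the absolute normalization. Give $\Omega_s$ the lattice of the N\'eron model and, at the infinite places, the dual of the Riemann form of $L$. Give $\Sym^T\Omega_s$ the quotient norms.

We use two standard estimates of Bost; see \cite{Graftieaux,Gaudron}. First, $\hat\mu_{\max}(\Omega_s)$ is bounded above by an affine function of the Faltings height of $A_s$, whose coefficients depend only on $g$ and the degree of the polarization. Second, $\hat\mu_{\max}(\Sym^TE)\le T(\hat\mu_{\max}(E)+O_g(1))$ for a hermitian vector bundle $E$ of rank $g$. The Faltings height of $A_s$ is $\ll1+h_M(s)$. The line spanned by $G(s)$ has degree at most the maximal slope of $\Sym^T\Omega_s\otimes\cN_{kP(s)}$, so
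\begin{equation}\label{EqSlope}
-\sum_v\log\|G(s)\|_v\le n\bigl(k^2\hat h(Q(s))+\varepsilon h_M(s)\bigr)+O\bigl(T(1+h_M(s))\bigr).
\end{equation}

Let $v$ be finite. The translate by $kP(s)$ of the formal group of the N\'eron model is an open unit polydisc. On it $\cN$ has an analytic frame of constant canonical norm, because the canonical metric comes from a cubist model; see \cite[\S4.3]{Bost}. As $\|e^*F\|_v\le1$, the non-archimedean Cauchy inequality gives $\|G(s)\|_v\le1$. If $s$ reduces at $v$ to a point of $C$, then all norms at $v$ are induced by our models over $\cX$. In this case $\|G(s)\|_v\le|\varpi(s)|_v^w$ for a local equation $\varpi$ of $C$. So the finite places contribute at least $w\,h_C(s)$ to the left side of \eqref{EqSlope}.

Let $v$ be infinite. In exponential coordinates $x$ centered at $kP(s)$, and in a frame of norm $1$ at the center, $e^*F$ is an entire function with modulus at most $2\exp(\eta n+O(n|x|^2))$. The implied constant depends only on $e$ and $L$. Cauchy's inequality on the sphere of radius $\sqrt{T/n}$ bounds its homogeneous part of degree $T$ on the unit sphere. The quotient norm on $\Sym^T$ exceeds this supremum norm by a factor of at most $\exp(O(T+1))$. Hence
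\[
\log\|G(s)\|_v\le\eta n+\frac T2\log\frac nT+O(T+1).
\]
The lemma follows from \eqref{EqSlope}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{MainThm}}
Put $\theta=T/n$. We claim that for $k$ large,
\begin{equation}\label{EqLowerT}
\theta\ge t:=\frac{c_4\tau}{\log(1/\tau)},\qquad\text{where }c_4=\min\{1/4,\kappa/8\}.
\end{equation}
This is clear if $\theta>\tau/4$. Otherwise $w>\tau n/4$ by Lemma~\ref{LemInsep}. We have $G(s_i)\neq0$ for all large $i$. Apply Lemma~\ref{LemHeight} to $s_i$, divide by $n$, and let $i\to\infty$ with $k$ and $n$ fixed. By \eqref{EqBounded} and \eqref{EqKappa},
\[
\frac{\kappa\tau}{4}\le c_1\varepsilon+\eta+c_5\Bigl(\theta+\frac1n\Bigr)+\frac\theta2\log\frac1\theta.
\]
Here $\eta=\kappa\tau/16$. Moreover $\varepsilon/\tau=c_2k^{1-N(b-1)}$ tends to $0$ as $k\to\infty$, since $b\ge2$ and $N\ge2$. So for $k$ large, and $n$ large in terms of $k$, we get
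\[
c_5\theta+\frac\theta2\log\frac1\theta\ge\frac{\kappa\tau}{8}.
\]
If $\theta<t$, then the left side is at most $(c_4/2+o(1))\tau$ as $k\to\infty$. This proves \eqref{EqLowerT}.

The section $F$ is non-zero and has bounded norm on $B(\CC)$. It vanishes at $kQ(s)$ to order at least $tn$ in every fiber, and $t\le k^{-N}$. Proposition~\ref{PropMult} and \eqref{EqParam} give
\[
c_2k\tau^b=\varepsilon\ge c\,\frac{k^2t^b}{\log(1/t)}\ge c_6\frac{k^2\tau^b}{(\log k)^{b+1}}.
\]
This fails once $k$ is a sufficiently large power of $p$. \qed

\section{Relative Bogomolov for hyperelliptic families}\label{SecHyp}

In this section we deduce Corollary~\ref{CorHyp} from Theorem~\ref{MainThm}. The computation is the simplest case of the stable reduction of $p$-cyclic covers, for which see Raynaud \cite{Raynaud} and Lehr and Matignon \cite{LM}.

\begin{proof}[Proof of Corollary~\ref{CorHyp}]
Let $S$ be a smooth curve with function field $\Qbar(t,\sqrt{f(t,a(t))})$ over which the family is smooth. Let $P$ be the section in the statement. It suffices to show that $P$ becomes vertical modulo $2$. Indeed, $P$ is then not torsion, and so it is generating.

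Fix a place of $\Qbar$ above $2$ with valuation ring $\cO$, and choose $\varpi$ with $\varpi^3=4$. Put $\Phi=f_x^2-2ff_{xx}$ and let $\xi\in\cO$. The polynomial $\Phi(t,a(t)-\varpi\xi)$ reduces to $f_x(t,a(t))^2$, which is non-zero and vanishes at $t_0$. So it has a root $t_\xi\in\cO$ that lifts $t_0$. We specialize to $t=t_\xi$.

Each of the $g$ roots of $f_x(t_0,x)$ lifts to a root $\alpha\in\cO$ of $\Phi(t_\xi,x)$. For the root $a(t_0)$ we take $\alpha=a(t_\xi)-\varpi\xi$. For each $\alpha$ write $f(t_\xi,\alpha+z)=\sum_ia_iz^i$. Then $a_0$ is a unit, because $f(t_0,x)$ is separable. In characteristic $2$ the derivative $f_x(t_0,x)$ is a square of degree $2g$, so each of its $g$ roots is exactly double. Hence $a_3$ is a unit too. The equation $\Phi(t_\xi,\alpha)=0$ says that $a_1^2=4a_0a_2$. So
\[
a_0+a_1z+a_2z^2=(b_0+b_1z)^2\quad\text{with }b_0\in\cO^\times\text{ and }b_1\in\cO.
\]
Substitute $z=\varpi u$ and $y=b_0+b_1z+2v$, and divide by $4$. The equation of the curve then reduces to
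\[
v^2+\overline b_0v=\overline a_3u^3.
\]
This is the elliptic curve $E$ over $\overline{\FF}_2$ with $j$-invariant $0$.

We have found $g$ distinct components of genus one, and each of them occurs in the stable reduction. The curve has genus $g$. So its stable reduction is of compact type, and its Jacobian has good reduction $E^g$. On the component attached to $a(t_0)$, the marked point specializes to a point with $u=\overline\xi$, and $\infty$ specializes to the origin. As $\overline\xi$ runs through $\overline{\FF}_2$, these points have unbounded order. Thus $P$ becomes vertical modulo $2$.
\end{proof}

Finally we check the example in the introduction. Let $g\ge3$ be odd, and take $f=x^{2g+1}+x+t$, $a=t$, and $t_0=1$. Modulo $2$ we have $f_x=(x^g+1)^2$. This polynomial has $g$ distinct roots, one of which is $1$, and $f(1,x)$ takes the value $1$ at each of them. Over $\Qbar$, the polynomial $x^{2g+1}+x$ has simple critical points with distinct critical values. So $f$ has the full symmetric group as Galois group over $\Qbar(t)$. By Zarhin's theorem \cite{Zarhin}, the geometric generic Jacobian has endomorphism ring $\ZZ$. In particular it is simple, and Corollary~\ref{CorHyp} applies.

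\end{document}
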